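\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,times,enumitem}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bb}{\operatorname{bb}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Rem}{\operatorname{Rem}}
\newcommand{\zz}{\mathfrak z}
\newcommand{\ub}{\bar u}
\newcommand{\xb}{\bar x}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\title{Survey propagation describes \\ the last solutions of random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
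For every $k\ge3$, we determine the cluster structure of random $k$-SAT at the moment it becomes unsatisfiable. The solutions of the last satisfiable formulas form a bounded number of frozen clusters, which behave like independent samples from the Survey Propagation marginals. We find the limit law of the number of clusters, clause by clause, and of the size of the last backbone. Neither concentrates. We also prove that at the threshold density Survey Propagation converges and gives the local statistics of the core of every solution.
\end{abstract}

\section{Introduction}

Let $C_1,C_2,\ldots$ be independent clauses on $N$ Boolean variables, each made of $k\ge3$ independent uniform literals. Write $\Phi_m=C_1\wedge\cdots\wedge C_m$, let $S_m$ be its set of solutions, and let $T$ be the last index with $S_T\ne\emptyset$. An event holds \emph{with high probability} (w.h.p.) if its probability is $1-o(1)$ as $N\to\infty$.

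M\'ezard, Parisi and Zecchina~\cite{MPZ} proposed a mechanism for the loss of satisfiability. The solutions split into distant clusters, in each of which many variables are frozen. Different clusters freeze a literal independently, with a probability that Survey Propagation (SP) computes from the formula. A new clause destroys the clusters in which all its literals are frozen to false, and the formula becomes unsatisfiable when the last cluster is destroyed. This is the one-step replica symmetry breaking (1RSB) picture. It yields a prediction for the threshold~\cite{MMZ}.

The predicted \emph{number} is now known to be correct. Ding, Sly and Sun~\cite{DSS} proved this for large $k$. Carenini~\cite{Carenini} showed that a threshold $r_k$ exists for all $k$. Achlioptas and Vorobyev first bounded $r_k$ by the prediction~\cite{AV1} and then proved equality for every $k\ge3$~\cite{AV2}. As they point out~\cite[\S1.7]{AV2}, their argument uses no correspondence between SP and clusters of solutions.

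Much less is known about the \emph{mechanism}. Clustering is known for $k\ge8$ and freezing for $k\ge9$, through moment bounds that do not identify the clusters with SP~\cite{MMoZ,ART}. For large $k$ there are sharp results on the onset of clustering~\cite{WYYZ}. The result closest to ours is that of Nam, Sly and Sohn~\cite{NSS} on regular NAE-SAT with large $k$: in the condensed phase, boundedly many clusters carry most solutions.

\subsection{Our contribution}

We prove the 1RSB picture at the threshold for every $k\ge3$, with no perturbation of the model and at the resolution of single clauses.

\paragraph{Every solution is described by SP (Theorem~\ref{thm:cores}, informal).}
At density $r_k+o(1)$, SP converges on the formula. The core of \emph{every} solution has the local statistics that SP predicts.

\paragraph{The last clusters (Theorem~\ref{thm:last}, informal).}
For fixed $n$, the solutions of $\Phi_{T-n}$ form boundedly many clusters at linear distance from each other. A typical literal is frozen to false in these clusters independently, with probability equal to its survey. Read backwards from $T$, the number of clusters converges to an explicit branching process. Its exponential growth rate is the rate at which the SP complexity decreases with the density.\bigskip

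In particular, we obtain the limit law of the fraction of variables that are constant on $S_T$. This \emph{backbone} fraction is the order parameter proposed in~\cite{MZKST}. Its limit is random, because the last clause can destroy several clusters at once. Table~\ref{tab:three} shows the law for $k=3$.

\begin{table}[ht]\centering
\caption{The last satisfiable $3$-SAT formula. The entries are computed from the ten-atom approximation to the SP law in~\cite{AV1}. They are illustrations and are not used in the proofs.}
\label{tab:three}
\begin{tabular}{lrrrr}
\toprule
Number of clusters&1&2&3&4\\
\midrule
Limiting probability&0.85&0.10&0.03&0.01\\
Backbone fraction&0.86&0.53&0.38&0.30\\
\bottomrule
\end{tabular}
\end{table}

We build on the computer-assisted results of~\cite{AV1,AV2} and need no further computation. Our results concern the threshold itself. We do not count clusters at a fixed density below $r_k$, and we do not locate $T$ more precisely than $r_kN+o(N)$.

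Section~\ref{sec:results} defines the objects and states the theorems. Section~\ref{sec:tree} proves two facts about the limiting tree. In Section~\ref{sec:interp} we use the tightness of the interpolation bound to prove Theorem~\ref{thm:cores}, and Section~\ref{sec:cores} draws geometric consequences. The main step is in Section~\ref{sec:leaders}. There we compute in two ways how the longest-lived solution meets one clause. One answer is a sum of squares and the other is zero, and this forces the last clusters to be independent. Section~\ref{sec:law} finds the law of their number.

\section{Survey Propagation and the main results}\label{sec:results}

Fix $k\ge3$ and write $r=r_k$. Two variables are adjacent if they share a clause. The \emph{ball} of radius $R$ around $v$ consists of the clauses containing a variable at distance less than $R$ from $v$, together with their variables. At density $r+o(1)$, balls converge in law to those of a rooted tree $\cT$. In $\cT$ each literal of each variable has $\Po(kr/2)$ child clauses, and each clause has $k-1$ child variables. Ball sizes have bounded moments. Hence, for fixed $R$, w.h.p.\ every set of $o(N)$ variables is within distance $R$ of only $o(N)$ variables.

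\subsection{Surveys and covers on the limiting tree}

A \emph{survey} is the probability that a literal is forced to be false. For a child clause $a$, let $p_a$ be the product of the surveys of its $k-1$ child literals. Let $U$ and $\bar U$ be the products of $1-p_a$ over the child clauses at $l$ and at $\neg l$. The surveys of $l$ and $\neg l$ are
\begin{equation}\label{eq:sp}
 u=\frac{U(1-\bar U)}{\zz},\qquad \ub=\frac{(1-U)\bar U}{\zz},\qquad \zz=U+\bar U-U\bar U.
\end{equation}
On a finite formula, start all messages at $1/2$ and run $L$ parallel rounds of~\eqref{eq:sp}, using all clauses of the variable in the last round. Call the result $x^{(L)}(l)$.

By~\cite[Theorem~2]{AV1} and~\cite[Theorems~1.1 and~1.2]{AV2}, the laws of these iterates on $\cT$ converge to a fixed law $\eta\ne\delta_0$ on $[0,1)$ of zero complexity. It satisfies $\int(1-u)^{-1}\eta(du)<\infty$, because it lies in one of the invariant classes of~\cite{AV1}. From now on $(u,\ub,\zz)$ is the output of~\eqref{eq:sp} with independent inputs of law $\eta$, and $P$ is a product of $k$ independent samples of $\eta$. Put
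\[
 c_h=\E u^h,\qquad g=-\E\ln(1-P)=\sum_{h\ge1}\frac{c_h^k}{h},\qquad \kappa=\E[u\ub].
\]
Zero complexity means that
\begin{equation}\label{eq:zero}
 \E\ln\zz+(k-1)rg=0.
\end{equation}
A variable can have one clause with $p_a>0$ at $l$ and many at $\neg l$. Therefore $\Prb(u>1/2,\ \ub>0)>0$, and $\eta$ charges every interval $(0,\varepsilon)$.

Equip $\cT$ with surveys that obey~\eqref{eq:sp} and that, at each depth, are independent samples of $\eta$ independent of the tree above. A \emph{cover} of a tree is a set of requests with two properties. A clause requests one of its literals exactly when the negations of all its other literals are requested, and no variable has both literals requested. Requested literals are \emph{forced true} and their negations are \emph{forced false}. The other variables are \emph{free}. We write $\tau$ for this partial assignment.

SP defines a random cover of $\cT$; see~\cite{BZ,MMW,DSS}. In a ball, declare each boundary literal false independently, with probability equal to its survey. Condition on the ball remaining satisfiable, and propagate requests. By~\eqref{eq:sp} these laws are consistent and do not depend on the choice of root. Deleting a typical clause leaves $k$ rooted trees, each with the cover generated by the requests directed towards its root. Their joint law is that of $k$ independent copies of the rooted model, multiplied by the density
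\begin{equation}\label{eq:clause-law}
 \frac{\one\{\text{the $k$ literals are not all forced false}\}}{1-u_1\cdots u_k},
\end{equation}
where $u_i$ is the survey of the $i$th literal in its own tree.

\subsection{Results that we use}

Besides the properties of $\eta$ and the interpolation bound, we use the following.
\begin{enumerate}[label=(\Alph*)]
\item\label{in:threshold} $T/N\to r$ in probability. With $\Po(rN)$ clauses, the minimum number $V_N$ of violated clauses has $\E V_N=o(N)$ \cite[Theorems~1.1 and~1.2]{AV2}.
\item\label{in:pure} Delete from $\cT$ the clauses with a forced true literal, and delete the forced false literals from the other clauses. Almost surely, pure-literal elimination removes each clause of this \emph{residual formula} after finitely many rounds \cite[\S\S3.3, 9.4 and~15]{AV2}.
\item\label{in:delete} Let the clauses arrive at rate one, and stop the clock at time $BN$, with $B$ fixed. Deleting all clauses that contain a prescribed variable delays unsatisfiability by more than $t$ with probability at most $C(1+t)^{-2(k-1)/k}$, uniformly in $N$. This is the deletion estimate of Panchenko~\cite[\S\S5--6]{Pan}, which builds on~\cite{Carenini,OAI}.
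\end{enumerate}

\subsection{The main results}

Cores are defined by the usual whitening procedure~\cite{MMW,ART}. Given a formula and an assignment $\sigma$, let $\Fr_0$ contain all variables. Put $v\in\Fr_{L+1}$ if $v$ supplies the only true literal of a clause whose other variables lie in $\Fr_L$. The \emph{core} $\tau_L(\sigma)$ is the restriction of $\sigma$ to $\Fr_L$, with the other variables declared free.

\begin{theorem}[The cores of all solutions]\label{thm:cores}
On $\cT$, the iterates $x^{(L)}$ at the root converge in mean square to the root surveys. Let $m=rN+o(N)$ be deterministic, and let $L=L_N\to\infty$ sufficiently slowly. Let $\psi$ be a bounded function of a ball of fixed radius marked with surveys and a partial assignment, continuous in the surveys. Then, in probability,
\[
 \max_{\sigma\in S_m}\Big|\frac1N\sum_v\psi\big(\Phi_m,v,x^{(L)},\tau_L(\sigma)\big)-\E\,\psi(\cT,\mathrm{root},u,\tau)\Big|\longrightarrow0,
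\]
where an empty maximum is zero.
\end{theorem}

Fix $0<\rho<2\kappa$. The \emph{clusters} of $S_m$ are its connected components when solutions within Hamming distance $\rho N$ are joined. For a set $K$ of assignments, $\bb(K)$ is the set of literals that are false throughout $K$.

Define a Markov chain as follows. Let
\begin{equation}\label{eq:J0}
 \Prb(J_0=j)=\frac{c_j^k}{jg}\qquad(j\ge1).
\end{equation}
Given $J_n$, draw a fresh copy of $P$. Let $J_{n+1}$ be the sum of $J_n$ independent geometric variables on $\{1,2,\ldots\}$ with success probability $1-P$.

\begin{theorem}[The last clusters]\label{thm:last}
Fix $k\ge3$ and $n\ge0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The numbers of clusters of $S_T,S_{T-1},\ldots,S_{T-n}$ converge jointly in law to $J_0,J_1,\ldots,J_n$.
\item Compute $x^{(L)}$ on $\Phi_T$, with $L\to\infty$ sufficiently slowly. For every continuous $\varphi$, uniformly over $h\ge1$ and distinct clusters $K_1,\ldots,K_h$ of $S_{T-n}$,
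\[
 \frac1{2N}\sum_{l\in\bb(K_1)\cap\cdots\cap\bb(K_h)}\varphi\big(x^{(L)}(l)\big)-\E\big[\varphi(u)u^h\big]\longrightarrow0
\]
in probability. Any two clusters freeze $(2\kappa+o(1))N$ variables to opposite values.
\end{enumerate}
The same holds for clauses on $k$ distinct variables, sampled with or without replacement.
\end{theorem}

\begin{corollary}[Backbone and complexity]\label{cor:backbone}
The fraction of variables that are constant on $S_{T-n}$ converges in law to $2c_{J_n}$. Moreover, $n^{-1}\ln J_n\to g$ almost surely.
\end{corollary}
\begin{proof}
For the first assertion take $\varphi=1$ and all the clusters. For the second, observe that $J_n$ is a Yule process run for a sum of $n$ independent times distributed as $-\ln(1-P)$.
\end{proof}

By~\cite{AV1}, $-g$ is the derivative of the SP complexity at $r$.

\section{Two properties of the limiting tree}\label{sec:tree}

The first property is endogeny, in the sense of Aldous and Bandyopadhyay~\cite{AB}. We show that its failure would let a second level of symmetry breaking improve a bound that is already tight. Toninelli~\cite{Ton} used a perturbation of this kind in the Sherrington--Kirkpatrick model.

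\begin{lemma}[Convergence of SP]\label{lem:endogeny}
The surveys are functions of $\cT$, and $x^{(L)}\to u$ in mean square.
\end{lemma}
\begin{proof}
Write $\E_1$ and $\Var_1$ for mean and variance given the tree. For $P$, condition on the $k$ independent trees of its factors. By~\ref{in:threshold} and the interpolation bound~\cite[Theorem~2.2]{Pan}, every zero-temperature M\'ezard--Parisi trial at density $r$ has nonnegative value. Take a trial with three levels. They draw the tree, then its root surveys, and then a state in $\{\text{true},\text{false},\text{free}\}$, encoded as a field in $\{1,-1,0\}$. Give the levels parameters $y_0<\theta y<y$. Let $y_0\downarrow0$, multiply by $\theta y$, and let $y\to\infty$. This gives
\[
 \E\ln\E_1\zz^\theta-(k-1)r\,\E\ln\E_1(1-P)^\theta\ge0\qquad(0<\theta<1).
\]
Both $\ln\zz$ and $\ln(1-P)$ are nonpositive and square integrable. For such a variable $X$, the second derivative of $\ln\E_1e^{\theta X}$ is at most $\E_1X^2$. We may therefore expand to second order at $\theta=0$. The linear term vanishes by~\eqref{eq:zero}, so
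\begin{equation}\label{eq:variance}
 \E\Var_1\ln\zz\ge(k-1)r\sum_{j=1}^kb_j.
\end{equation}
Here $b_j$ is the expected squared norm of the degree-$j$ part of $\ln(1-u_1\cdots u_k)$ in its conditional Hoeffding decomposition.

Given the tree, $Y=\ln\zz$ is a function of the independent variables $p_a$. Its Hoeffding decomposition gives
\[
 2\Var_1Y\le\sum_a\Big[\Var_1\E_1(Y\mid p_a)+\E_1\Var_1\big(Y\mid(p_{a'})_{a'\ne a}\big)\Big],
\]
since the right side counts every component at least twice. Deleting $a$ subtracts $\ln(1-p_au')$ from $Y$, where $u'$ is the survey of the root literal of $a$ computed without $a$. By the Mecke formula for the Poisson clauses, the right side has mean
\[
 kr\Big[\sum_j\frac{k-j}k\,b_j+\sum_jb_j-\frac{b_1}k\Big].
\]
Comparison with~\eqref{eq:variance} gives $\sum_{j\ge3}(j-2)b_j\le0$. As $k\ge3$, we obtain $b_k=0$. Expanding the logarithm,
\[
 b_k=\sum_{h,h'\ge1}\frac{\big(\E\operatorname{Cov}_1(u^h,u^{h'})\big)^k}{hh'}\ge(\E\Var_1u)^k,
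\]
because all the covariances are nonnegative. Thus $u$ is a function of $\cT$.

Approximate $u$ within $\varepsilon$ in $L^2$ by a bounded function of the ball of radius $R$. The iterates at depth $R$ are independent, are independent of this ball, and converge in law to $\eta$. By continuity of~\eqref{eq:sp}, the pair consisting of the ball and $x^{(L)}$ converges in law to the ball and $u$. Hence $\limsup_L\|x^{(L)}-u\|_2\le2\varepsilon$.
\end{proof}

Given a partial assignment, call every literal of a free variable \emph{$0$-stuck}. Call such a literal $l$ \emph{$(n+1)$-stuck} if some clause containing $\neg l$ has each of its other literals false or $n$-stuck.

\begin{lemma}[No stuck literals]\label{lem:stuck}
Almost surely no literal of $\cT$ is $n$-stuck under $\tau$ for every $n$.
\end{lemma}
\begin{proof}
Call such a literal stuck. The model is unimodular, so it suffices to consider a root literal. Suppose it is stuck with probability $q>0$. By~\eqref{eq:clause-law}, with probability at least $q^k$ all literals of a typical clause are stuck in their own trees. The clause then sends no request, so these trees keep their covers. Since degrees are finite, each stuck literal has a witnessing clause whose other literals are forced false or stuck. Choosing witnesses recursively gives a family of residual clauses in which every free variable occurs with both signs. Pure-literal elimination removes none of them, contrary to~\ref{in:pure}.
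\end{proof}

\section{From interpolation to all solutions}\label{sec:interp}

Call an assignment of a ball of $\cT$ \emph{compatible} if it satisfies the ball and agrees with $\tau$ on the forced variables of the ball.

\begin{proposition}[Every solution extends a cover]\label{prop:extend}
Let $\psi$ be a bounded function of a ball of radius $R$ and an assignment of that ball. Let $\Psi$ be the expectation on $\cT$ of the maximum of $\psi$ over compatible assignments. If $m=rN+o(N)$ and $\varepsilon>0$, then w.h.p.\ every $\sigma\in S_m$ satisfies
\[
 \frac1N\sum_v\psi(\Phi_m,v,\sigma)\le\Psi+\varepsilon.
\]
\end{proposition}

\subsection{The interpolation remainder}

We use the method of Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT}, arranged so that its remainder records frozen literals.

A \emph{system} consists of an energy $H:\{0,1\}^N\to\mathbb R$, a list of clauses, and a list of \emph{slots} $(l,p)$. Each slot is active independently with probability $p$, and then acts as the unit clause $l$. Let $W$ be the set of active slots. Let $V(\sigma,W)$ count the clauses and active slots that $\sigma$ violates. For $y>0$ put
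\[
 f(W)=\max_\sigma e^{-H(\sigma)-yV(\sigma,W)},\qquad Z=\E_Wf(W).
\]
Let $1-b_l(W)\in[e^{-y},1]$ be the factor by which the unit clause $l$ would multiply $f(W)$. A clause $l_1\vee\cdots\vee l_k$ then multiplies $f(W)$ by $1-\min_ib_{l_i}$.

Let $\xi$ be uniform on $[0,1]$ and put $\omega_l=\one\{b_l(W)>\xi\}$. Brackets $\langle\cdot\rangle$ average over independent replicas of $(W,\xi)$, with the law of $W$ reweighted by $f(W)/Z$. Define the overlaps
\[
 Q_h=\frac1{2N}\sum_l\omega_l^1\cdots\omega_l^h .
\]

Start from any random system with integrable $\ln Z$. For $0\le a\le\alpha$, independently add $\Po(aN)$ random clauses and $\Po(k(\alpha-a)N)$ random slots. A random slot has a uniform literal, and its $p$ is a product of $k-1$ independent samples of $\eta$. Put
\[
 \phi(a)=N^{-1}\E\ln Z+(k-1)g(\alpha-a).
\]

\begin{lemma}[Interpolation]\label{lem:interp}
We have $\phi'(a)=-\Rem(a)\le0$, where
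\[
 \Rem(a)=\sum_{h\ge1}\frac1h\,\E\big\langle Q_h^k-kc_h^{k-1}Q_h+(k-1)c_h^k\big\rangle .
\]
\end{lemma}
\begin{proof}
A new clause multiplies $Z$ by $1-\langle\omega_{l_1}\cdots\omega_{l_k}\rangle$, and a new slot multiplies it by $1-p\langle\omega_l\rangle$. Both factors are at least $e^{-y}$. Their mean logarithms are $-\sum_h\E\langle Q_h^k\rangle/h$ and $-\sum_hc_h^{k-1}\E\langle Q_h\rangle/h$. Differentiating the Poisson means gives the formula. Its summands are nonnegative by convexity.
\end{proof}

If the initial system is empty and $\alpha=r$, the variables decouple at $a=0$. By~\eqref{eq:zero}, for all $a$,
\begin{equation}\label{eq:start}
 \phi(a)\le\phi(0)\le\varepsilon_y:=\E\ln(1+e^{-y}/\zz),
\end{equation}
and $\varepsilon_y\to0$ as $y\to\infty$.

The next lemma shows that when the remainder is small, unfrozen literals can be made true simultaneously. Pinning yields a similar conclusion for linear equations~\cite{ACGM}.

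\begin{lemma}[Small remainder]\label{lem:cavity}
Consider interpolating systems with $N\to\infty$, $y\to\infty$, $(\alpha-a)N\to\infty$ and $\Rem(a)\to0$. Let $l_1,\ldots,l_n$ be independent uniform literals. For $I\subseteq[n]$, let $f_I$ be $f$ after adding the unit clauses $l_i$, $i\in I$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The law of $(\omega_{l_1},\ldots,\omega_{l_n})$ under $\langle\cdot\rangle$ converges in distribution to a product of Bernoulli laws whose means are independent samples of $\eta$.
\item $\E\big\langle|f_I/f-\prod_{i\in I}(1-\omega_{l_i})|\big\rangle\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Strict convexity gives $\E\langle|Q_h-c_h|\rangle\to0$ for every $h$. A joint moment of the numbers $\langle\prod_{i\in I}\omega_{l_i}\rangle$ is the mean of a product of overlaps, one for each $i$. It therefore converges to the corresponding product of moments of $\eta$. This proves (a).

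For fixed $W$ the indicators $\omega_l$ are monotone in $\xi$. Hence
\[
 \frac1{2N}\sum_l2b_l(1-b_l)=\E_{\xi,\xi'}|Q_1(W,\xi)-Q_1(W,\xi')|,
\]
so $b_{l_i}-\omega_{l_i}\to0$ in mean. We also have
\begin{equation}\label{eq:upper-product}
 f_I/f\le\min_{i\in I}(1-b_{l_i})=\E_\xi\prod_{i\in I}(1-\omega_{l_i}),
\end{equation}
and the mean of the right side tends to $(1-c_1)^{|I|}$. It suffices to prove that the left side has the same limiting mean.

Add random slots at the literals $l_i$, $i\in I$. Since the Poisson number of slots has diverging mean, this changes the law of the system by $o(1)$ in total variation. So $Q_1$ still concentrates at $c_1$. Restrict the new brackets to the event that all added slots are active, and use that the new $Z$ is at most the old one. For $j\notin I$ we obtain
\[
 c_1^{(k-1)|I|}\,\E\big\langle|\E_{l_j}f_{I\cup\{j\}}-(1-c_1)f_I|/f\big\rangle\to0 .
\]
Induction on $|I|$ gives $\E\langle f_I/f\rangle\to(1-c_1)^{|I|}$, proving (b).
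\end{proof}

\subsection{Proofs of the local statements}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
Assume $|\psi|\le1$ and fix a small $\delta>0$. We write $o_\delta(1)$ for errors that vanish with $\delta$. By~\ref{in:threshold}, we can choose $y\to\infty$ and $s\to0$ so slowly that
\[
 \varepsilon_y=o(s),\qquad y\big(\E V_N+|m-rN|+\sqrt N\big)=o(sN).
\]
Let $\Phi'$ have $\Po((1-\delta)rN)$ clauses. For $0\le t\le s$, start from $\Phi'$ with energy $H=-t\sum_v\psi(\Phi',v,\sigma)$ and interpolate with $\alpha=\delta r$. Write $\phi_t$ and $\Rem_t$ for the resulting functions. By~\eqref{eq:start}, $\phi_0(a)\le\varepsilon_y$. Also $|\phi_t-\phi_0|\le t$ and $\phi_0(\alpha)=-y\E V_N/N$. Thus
\begin{equation}\label{eq:small-rem}
 \int_0^\alpha\Rem_t(a)\,da\le2s+o(s).
\end{equation}
Let $\psi^*(W)$ be the largest value of $\psi(\Phi',1,\sigma)$ over the maximizers $\sigma$ in $f(W)$. By monotonicity in $a$, differentiation in $t$, and symmetry of the variables,
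\begin{equation}\label{eq:tilt}
 \phi_s(\alpha)\le\frac1\alpha\int_0^\alpha\phi_s(a)\,da\le\varepsilon_y+s\,\E\langle\psi^*\rangle,
\end{equation}
where on the right $(a,t)$ is uniform on $[0,\alpha]\times[0,s]$.

We claim that $\E\langle\psi^*\rangle\le\Psi+o_\delta(1)+o(1)$. Expose the ball $\Delta$ of radius $R+1$ around variable $1$ in $\Phi'$. Its \emph{interior} consists of the variables at distance at most $R$. Up to an error $o_\delta(1)+o(1)$ in total variation, $\Delta$ is a ball of $\cT$ and no added clause or slot meets its interior. Fix such a ball, with $j$ interior variables. Remove these variables and their clauses, and compute $H$ on the remaining formula. The result is the same interpolating system on $N-j$ variables, with densities changed by $O(1/N)$. The boundary literals $l_1,\ldots,l_n$ of $\Delta$ are asymptotically independent and uniform, and they are independent of this system. By~\eqref{eq:small-rem} for $N-j$ variables, Lemma~\ref{lem:cavity} applies for all but an $o(1)$ fraction of the pairs $(a,t)$.

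Now restore $\Delta$. The energy $H$ changes by at most $2s$ times the number of variables within distance $2R+2$ of the root, which is $o(1)$ in probability. Call $I\subseteq[n]$ sufficient if $\Delta$ can be satisfied when the true boundary literals are those indexed by $I$. The weight $f(W)$ is multiplied by
\[
 \max_{I\text{ sufficient}}f_I/f+o(1)=\one\big\{\{i:\omega_{l_i}=0\}\text{ is sufficient}\big\}+o(1),
\]
by Lemma~\ref{lem:cavity}(b). When the indicator is one, every maximizer satisfies $\Delta$ and falsifies each $l_i$ with $\omega_{l_i}=1$, outside an event of probability $o(1)$. Indeed, any other assignment has weight $o(f)$. By Lemma~\ref{lem:cavity}(a), the reweighted law of $(\omega_{l_i})$ converges to a product law with means from $\eta$, conditioned on $\Delta$ remaining satisfiable. The limiting normalizer is positive, since all surveys are below one. This conditioned law defines $\tau$, and unit propagation shows that the maximizers are compatible on the ball of radius $R$. The claim follows.

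At $a=\alpha$ we have a formula $\Phi$ with $\Po(rN)$ clauses and no slots. Thus $\phi_s(\alpha)=s\,\E X$, where
\[
 X=\max_\sigma\Big\{\frac1N\sum_v\psi(\Phi',v,\sigma)-\frac{y}{sN}V_\Phi(\sigma)\Big\}.
\]
Adding a clause changes $NX$ by at most $y/s$ plus twice the number of variables within distance $R$ of it. The Poisson Poincar\'e inequality gives $\Var X=O(y^2/(s^2N))=o(1)$. By~\eqref{eq:tilt}, $X\le\Psi+o_\delta(1)$ w.h.p. Couple $\Phi$ and $\Phi_m$ as prefixes of one sequence. Then every $\sigma\in S_m$ has $yV_\Phi(\sigma)=o(sN)$, and the balls of $\Phi'$ and $\Phi_m$ agree at all but an $o_\delta(1)$ fraction of the variables. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cores}]
The first assertion is Lemma~\ref{lem:endogeny}. For fixed $L$, the summand is a bounded function of $\sigma$ on a larger ball. Let $\sigma$ be compatible on such a ball of $\cT$. Induction on $L$ shows two things. Every forced variable lies in $\Fr_L$, by way of a requesting clause. If a free variable lies in $\Fr_L$, then its literal that is false under $\sigma$ is $L$-stuck. By Lemmas~\ref{lem:endogeny} and~\ref{lem:stuck}, the maximum and the minimum of the summand over compatible $\sigma$ therefore both converge in probability to $\psi(\cT,\mathrm{root},u,\tau)$ as $L\to\infty$. Apply Proposition~\ref{prop:extend} to the summand and to its negative, and then let $L$ grow slowly.
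\end{proof}

We also need the same statement at a clause. For a clause $e$ of $\Phi_m$, compute $x^{(L)}$ and $\tau_L(\sigma)$ with $e$ deleted. Let $\chi(e,\sigma)$ be a bounded continuous function of the resulting surveys and states of its $k$ literals and their negations. Then
\begin{equation}\label{eq:clause-average}
 \max_{\sigma\in S_m}\Big|\frac1m\sum_e\chi(e,\sigma)-\E\chi\Big|\longrightarrow0
\end{equation}
in probability, where $\E\chi$ is taken under~\eqref{eq:clause-law}. To see this, charge each clause to its first variable, truncate the degrees, and repeat the proof above. A compatible assignment is also compatible with the covers left by deleting $e$, since these force fewer variables.

\section{The geometry of cores}\label{sec:cores}

By~\ref{in:threshold} there are deterministic $m_0,m_1=rN+o(N)$ such that $T-m_0\to\infty$ in probability and $T<m_1$ w.h.p. Put $\cS=S_{m_0}$. Compute $x=x^{(L)}$ and all cores in $\Phi_{m_0}$, and put $\xb(l)=x(\neg l)$. Let $F(\sigma)$ be the set of literals that are false in the core of $\sigma$, and let $\neg F(\sigma)$ be the set of their negations. For a set $A$ of literals and a polynomial $\varphi$, write
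\[
 \mu(A)=\frac{|A|}{2N},\qquad \mu(\varphi;A)=\frac1{2N}\sum_{l\in A}\varphi\big(x(l),\xb(l)\big).
\]
Inside an expectation, $\varphi$ stands for $\varphi(u,\ub)$.

From now on, $o(1)$ tends to zero in probability, uniformly over the solutions involved. We write $A\lesssim B$ if $\mu(A\setminus B)=o(1)$, and $A\approx B$ if also $B\lesssim A$. Slowly varying parameters, including $L$, are chosen to work also for $m_0+n$, for every fixed $n$. Theorem~\ref{thm:cores} gives
\begin{equation}\label{eq:calibration}
 \mu(\varphi;\text{all literals})=\E\varphi+o(1),\qquad \mu(\varphi;F(\sigma))=\E[\varphi u]+o(1).
\end{equation}

\begin{lemma}[Repair]\label{lem:repair}
Fix $n$, and let $Y$ be a set of $o(N)$ variables. For each $\sigma\in\cS$, all but an $o(1)$ fraction of the $n$-tuples of literals have the following property. Some $\sigma'\in\cS$ agrees with $\sigma$ on $Y$, is within distance $o(N)$ of $\sigma$, and makes true every literal of the tuple outside $F(\sigma)$.
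\end{lemma}
\begin{proof}
Fix $R$. Suppose $v\notin\Fr_R$ and its ball of radius $R+1$ is a tree. Flip $v$. Each clause that this violates contains another variable outside $\Fr_{R-1}$. Flip one such variable per clause and continue. The process stops inside the ball and ends at a solution. Repairs in disjoint balls can be combined. Only an $o(1)$ fraction of tuples have balls that contain cycles, meet $Y$, or meet each other. The proof of Theorem~\ref{thm:cores} bounds $|\Fr_R\setminus\Fr_L|/N$ by $o(1)$ plus a quantity that vanishes as $R\to\infty$. Let $R$ grow slowly.
\end{proof}

\begin{lemma}[Few cores]\label{lem:few}
Fix $\vartheta,\gamma>0$. W.h.p.\ there is no family of $e^{\gamma N}$ solutions in $\cS$ with $\mu(F(\sigma)\triangle F(\sigma'))\ge\vartheta$ for all pairs.
\end{lemma}
\begin{proof}
Let $W$ contain each literal independently with a small probability $\lambda$. Let $q$ be the probability, given $\Phi_{m_0}$, that some solution makes all of $W$ true. Apply Lemma~\ref{lem:interp} with $\alpha=r$, starting from one slot $(l,\lambda)$ at every literal. Now
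\[
 \phi(0)\le\E\ln\big(\zz(1-\lambda u-\lambda\ub)+e^{-y}\big)+(k-1)rg,
\]
whose limit as $y\to\infty$ is at most $-2\lambda c_1$. At $a=r$, one clause changes $\ln Z$ by at most $y$. Hence $\ln Z$ concentrates, and $Z\ge e^{-o(N)}q$. It follows that
\begin{equation}\label{eq:units}
 q\le e^{-2\lambda N(c_1-o(1))}.
\end{equation}

Fix $\varepsilon>0$, and choose $R$ and then $M$ large. Call a variable ordinary if its ball of radius $2R+3$ is a tree with at most $M$ variables. Let $\mathcal E_\sigma$ be the event that the literals of $W$ lie on ordinary variables at mutual distance greater than $2R+2$, and that none is false in $\tau_R(\sigma)$. On this event, the repairs above make all of $W$ true.

Choose $n=\lfloor2\lambda(1-c_1)N\rfloor$ such literals one at a time. If $\lambda$ is small enough, there are always at least $2N(1-c_1-\varepsilon)$ choices. Therefore
\[
 \Prb_W(\mathcal E_\sigma)\ge\frac{[2N(1-c_1-\varepsilon)]^n}{n!}\lambda^n(1-\lambda)^{2N}\ge e^{-2\lambda N(c_1+\vartheta/8)}
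\]
for $\varepsilon$ and $\lambda$ small in terms of $\vartheta$. For two members of the family, $\mathcal E_\sigma\cap\mathcal E_{\sigma'}$ requires $W$ to avoid $F(\sigma)\cup F(\sigma')$. Its probability is at most $e^{-2\lambda N(c_1+\vartheta/2-o(1))}$. Take $\lambda\vartheta/2<\gamma$ and apply the Bonferroni inequality to $\lceil e^{\lambda\vartheta N/2}\rceil$ members. It gives $q\ge\frac12e^{-2\lambda c_1N+\lambda\vartheta N/4}$, contradicting~\eqref{eq:units}.
\end{proof}

\begin{lemma}[Separation]\label{lem:separation}
There is $\gamma_N\to0$ such that any $\sigma,\sigma'\in\cS$ that agree on the first $\gamma_NN$ variables satisfy $F(\sigma)\approx F(\sigma')$.
\end{lemma}
\begin{proof}
Let $l\in F(\sigma)\setminus F(\sigma')$. Suppose its ball of radius $n$ contains no literal of $F(\sigma)\cap\neg F(\sigma')$ and no variable of $\Fr_{L-1}\setminus\Fr_L$ for $\sigma$. Following the clauses that keep variables in the core of $\sigma$ shows that $l$ is $n$-stuck for the core of $\sigma'$. By Theorem~\ref{thm:cores} and Lemma~\ref{lem:stuck}, few literals are $n$-stuck when $n$ is large, and $|\Fr_{L-1}\setminus\Fr_L|=o(N)$. Hence for each $\vartheta>0$ there is $\vartheta'>0$ such that w.h.p., for all pairs,
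\[
 \mu(F(\sigma)\triangle F(\sigma'))\ge\vartheta\quad\Longrightarrow\quad\mu(F(\sigma)\cap\neg F(\sigma'))\ge\vartheta'.
\]

Fix $\gamma>0$. By Lemma~\ref{lem:few}, the sets $F(\sigma)$ have a net of accuracy $\gamma\vartheta'/16$ and size $e^{o(N)}$. Choose a uniform set $Y$ of $\gamma N$ variables. A union bound shows that w.h.p.\ every net pair with $\mu(F\cap\neg F')\ge\vartheta'/2$ has at least $\gamma\vartheta'/4$ of this mass on $Y$. Thus any two solutions whose cores are $\vartheta$ apart disagree somewhere on $Y$. By symmetry we may take $Y$ to be the first $\gamma N$ variables. Let $\gamma$ and $\vartheta$ tend to zero slowly.
\end{proof}

\begin{lemma}[Connection]\label{lem:connection}
Let $m_0\le m\le m_1$. Any $\sigma,\sigma'\in S_m$ with $F(\sigma)\approx F(\sigma')$ are joined in $S_m$ by a path with steps of length $o(N)$.
\end{lemma}
\begin{proof}
Fix the core of $\sigma$ and run $n$ rounds of pure-literal elimination on what remains of $\Phi_m$. Make each pure literal true, and set to $1$ each variable that no longer occurs. Apply these changes to $\sigma$ one at a time. A literal made false occurs only in clauses satisfied by the core or by an earlier round, so we stay in $S_m$. By Theorem~\ref{thm:cores} and~\ref{in:pure}, the fraction of variables left unassigned is small when $n$ is large. The assigned values are local functions of the formula and the core. Doing the same for $\sigma'$ therefore gives a solution that agrees with the first at all but $o(N)$ of the assigned variables. Let $n$ grow slowly.
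\end{proof}

\section{The last clusters are independent}\label{sec:leaders}

The \emph{lifetime} of $\sigma\in\cS$ is the largest $m$ with $\sigma\in S_m$. List $\cS$ by decreasing lifetime, breaking ties lexicographically. Each $S_m$ with $m\ge m_0$ is an initial segment of the list. A \emph{class} consists of the solutions with a given lifetime and given values on the first $\gamma_NN$ variables. Classes are intervals of the list.

By Lemma~\ref{lem:separation}, members of one class have nearly equal cores. We apply Lemma~\ref{lem:repair} with $Y$ containing the first $\gamma_NN$ variables and those of $C_{m_0+1},\ldots,C_{m_1}$. Repairs then stay in the same class. In particular,
\begin{equation}\label{eq:class}
 \bb(\text{class of }\sigma)\lesssim F(\sigma).
\end{equation}

Let $A(\sigma)$ be the set of literals that are false in all solutions preceding $\sigma$, and put
\[
 D(\sigma)=A(\sigma)\cap\neg F(\sigma).
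\]
If $l\in D(\sigma)$, then $\sigma$ is the first solution in which $l$ is true. The sets $D(\sigma)$ are therefore disjoint.

Say that $\sigma$ is \emph{calibrated on $A$} if, for every polynomial $\varphi$, both differences
\begin{equation}\label{eq:errors}
 \mu(\varphi;A\cap F(\sigma))-\mu(x\varphi;A),\qquad \mu(\varphi;A\cap\neg F(\sigma))-\mu(\xb\varphi;A)
\end{equation}
are $o(1)$. This says that, given the surveys, the core of $\sigma$ is independent of $A$.

\subsection{Inserting one clause}

Adding a clause to $\Phi_{m_0}$ only replaces $m_0$ by $m_0+1$. Ruzmaikina and Aizenman~\cite{RA} used an invariance of this kind to characterize the leading edge of competing particle systems. Here we combine it with~\eqref{eq:clause-average}.

\begin{proposition}[Leaders]\label{prop:leaders}
There are solutions $\sigma_1,\sigma_2,\ldots$, in the order of the list and starting with its first element, such that for each fixed $h\ge0$ the following holds w.h.p. Write $F_i=F(\sigma_i)$ and $A_i=A(\sigma_i)$. The solution $\sigma_{h+1}$ exists and is calibrated on $A_{h+1}$, and
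\[
 A_{h+1}\approx F_1\cap\cdots\cap F_h,\qquad \mu(\varphi;A_{h+1})=\E[\varphi u^h]+o(1).
\]
Every $\sigma$ preceding $\sigma_{h+1}$ satisfies $A_{h+1}\lesssim F(\sigma)$.
\end{proposition}
\begin{proof}
Let $e=(l_1,\ldots,l_k)$ be an independent clause, and let $\sigma^*$ be the first solution in the list that satisfies it. It exists w.h.p.\ and is a symmetric function of the $m_0+1$ clauses of $\Phi_{m_0}\wedge e$. By~\eqref{eq:clause-average}, $\E\chi(e,\sigma^*)$ converges to the mean of $\chi$ under~\eqref{eq:clause-law}.

On the other hand, $\sigma^*=\sigma$ exactly when $\sigma$ satisfies $e$ and every $l_i$ lies in $A(\sigma)$. We include in $\chi$ the factor $\one\{l_k\in\neg F(\sigma)\}$. Then $\sigma$ satisfies $e$ automatically, and for each $\sigma$ the average over $e$ factorizes.

First take $\chi=w(l_1)w(l_2)\one\{l_k\in\neg F(\sigma)\}$, where $w=\varphi\cdot(\one_{F(\sigma)}-x)$ or $w=\varphi\cdot(\one_{\neg F(\sigma)}-\xb)$. This uses $k\ge3$. On the tree, the last factor makes the indicator in~\eqref{eq:clause-law} equal to one, and $w$ is centered given the surveys. The limiting mean is zero. Hence, with $G(\sigma)$ the corresponding difference in~\eqref{eq:errors} for $A=A(\sigma)$,
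\begin{equation}\label{eq:squares}
 \E\sum_{\sigma\in\cS}G(\sigma)^2\,\mu(A(\sigma))^{k-3}\,\mu(D(\sigma))\longrightarrow0 .
\end{equation}
Call $\sigma$ a \emph{leader} if $|G(\sigma)|\le\varepsilon_N$ for both differences and all monomials $\varphi$ of degree at most $1/\varepsilon_N$. For monomials, $|G(\sigma)|\le\mu(A(\sigma))$. So if $\varepsilon_N\to0$ slowly enough, \eqref{eq:squares} shows that the sets $D(\sigma)$ of nonleaders have total mass $o(1)$. By~\eqref{eq:calibration}, the first solution is a leader. Let $\sigma_1,\sigma_2,\ldots$ be the leaders in order.

Next take $\chi=\xb(l_k)\one\{l_k\in\neg F(\sigma)\}$. Expanding~\eqref{eq:clause-law} in a geometric series and discarding nonleaders gives
\begin{equation}\label{eq:mass}
 \E X\to\sum_{h\ge0}t_h,\qquad X=\sum_i\mu(A_i)^{k-1}\mu(\xb;D(\sigma_i)),\qquad t_h=c_h^{k-1}\E[\ub^2u^h]>0.
\end{equation}
By disjointness, $X\le1$.

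If $\sigma_{i+1}$ is in a later class than $\sigma_i$, then $A_{i+1}\lesssim A_i\cap F_i$ by~\eqref{eq:class}. Suppose $\sigma_1,\ldots,\sigma_{h+1}$ exist and lie in distinct classes. Calibration and induction give
\begin{equation}\label{eq:thin}
 \mu(\varphi;A_{h+1})\le\E[\varphi u^h]+o(1)\qquad\text{for polynomials }\varphi\ge0\text{ on }[0,1]^2.
\end{equation}
Thus term $h+1$ of $X$ is at most $t_h+o(1)$. That term and all later ones together are at most $\mu(\xb;A_{h+1})\le\E[\ub u^h]+o(1)$.

Suppose instead that a leader $\sigma_i$ is preceded by a member $\sigma$ of its own class. The literals of $D(\sigma_i)$ are false under $\sigma$, and $F(\sigma)\approx F_i$. Hence $\mu(D(\sigma_i))=o(1)$. By calibration $\mu(\xb;A_i)=o(1)$, so the terms from $i$ onwards sum to $o(1)$.

Since $\E[\ub u^h]\to0$, these bounds give $X\le\sum_ht_h+o(1)$ in all cases. By~\eqref{eq:mass}, $X\to\sum_ht_h$ in probability. Every $t_h$ is positive, so no term can be lost. Thus w.h.p.\ any fixed number of leaders exist, each is first in its class, and each term attains its bound. In particular $\mu(A_{h+1})=c_h+o(1)$.

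Applying~\eqref{eq:thin} to a monomial $\varphi$ and to $1-\varphi$ now gives equality in~\eqref{eq:thin}. Comparing masses gives $A_{i+1}\approx A_i\cap F_i$. The last assertion follows from~\eqref{eq:class}, since $\sigma_{h+1}$ is first in its class.
\end{proof}

\begin{lemma}[Two alternatives]\label{lem:dichotomy}
Fix $h\ge1$ and put $\delta_h=\frac12\E[\ub u^h]$. W.h.p.\ the following holds. Let $\varsigma_1,\ldots,\varsigma_h$ precede $\sigma$, and put $E=\bigcap_iF(\varsigma_i)$. Suppose that $\mu(E)=c_h+o(1)$ and $\mu(E\setminus A(\sigma))\le\delta_h$. Then either $\sigma$ is calibrated on $E$, or $\sigma$ and all its predecessors are false on a single set $E'\approx E$.
\end{lemma}
\begin{proof}
If $\sigma$ came after $\sigma_{h+1}$, then $A(\sigma)\subseteq A_{h+1}\setminus D(\sigma_{h+1})$ would have mass at most $c_h-2\delta_h+o(1)$. So $\sigma$ equals or precedes $\sigma_{h+1}$. Each $\varsigma_i$ then precedes $\sigma_{h+1}$, whence $A_{h+1}\lesssim E$. The masses agree, so $A_{h+1}\approx E$. If $\sigma=\sigma_{h+1}$, the first alternative holds. Otherwise the second holds with $E'=A_{h+1}$.
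\end{proof}

\subsection{Removing selected clusters}

Proposition~\ref{prop:leaders} does not exclude further clusters hidden between the leaders. We expose them by inserting several clauses. Lemma~\ref{lem:dichotomy} also holds with $m_0+n$ in place of $m_0$. Moreover, $n$ random clauses change the surveys and cores at only $o(N)$ literals. By Markov's inequality we obtain the following \emph{insertion principle}. W.h.p., for all but an $o(1)$ fraction of the $n$-tuples of clauses, Lemma~\ref{lem:dichotomy} holds for the sublist of solutions that satisfy the tuple. We may therefore choose the tuple from any set of measure bounded away from zero, even one that depends on the list.

\begin{proposition}[Independence and freezing]\label{prop:structure}
For each fixed $j$, the following hold w.h.p. Write $E_I=\bigcap_{i\in I}F_i$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For all $I\subseteq[j]$ and each polynomial $\varphi$, $\mu(\varphi;E_I)=\E[\varphi u^{|I|}]+o(1)$. For distinct $i,i'\le j$, $\mu(F_i\cap\neg F_{i'})=\kappa+o(1)$.
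\item The solutions preceding $\sigma_{j+1}$ split into groups $K_1,\ldots,K_j$ with $\sigma_i\in K_i$ and $F_i\lesssim\bb(K_i)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) for $j=1$ is~\eqref{eq:calibration}, and (b) for $j=0$ is empty. Assume (a) for $j$ and (b) for $j-1$. We prove (b) for $j$ and (a) for $j+1$.

Let $d_i(\sigma)$ be the mass of the literals of $F_i$ that are true under $\sigma$. Each variable on which the cores of $\sigma_i$ and $\sigma_{i'}$ conflict contributes to $d_i$ or to $d_{i'}$. Hence
\begin{equation}\label{eq:apart}
 d_i(\sigma)+d_{i'}(\sigma)\ge\kappa-o(1)\qquad(i\ne i').
\end{equation}
Scan the list, putting each solution in a group $i\le j$ that minimizes $d_i$. Fix $\vartheta>0$, small in terms of $j$ and $k$. Let $\sigma^\circ$ be the first solution whose addition to its group $i_0$ makes $\mu(F_{i_0}\setminus\bb(\text{group }i_0))$ exceed $\vartheta$.

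By the induction hypothesis and~\eqref{eq:apart}, $\sigma_i$ goes to group $i$ for $i\le j$, and the scan passes $\sigma_j$ without stopping. It stops at $\sigma_{j+1}$ at the latest, since that solution is true on a part of $E_{[j]}$ of mass $2\delta_j-o(1)$. Let $B_i$ be the set of literals false throughout group $i$ just before $\sigma^\circ$ is added. Then $\mu(F_i\setminus B_i)\le\vartheta$.

\emph{Step 1: $\sigma^\circ$ is far from every group.} For each $i\ne i_0$, insert a clause with all its literals in $B_i$, the first also in $\neg B_{i_0}$, and the second true under $\sigma^\circ$. The choices for the first literal have mass at least $\kappa-2\vartheta-o(1)$. By~\eqref{eq:apart}, those for the second have mass at least $\kappa/2-\vartheta-o(1)$. So the insertion principle applies. The solution $\sigma^\circ$ survives, and its surviving predecessors are exactly group $i_0$. Apply Lemma~\ref{lem:dichotomy} with $h=1$ and $E=F_{i_0}$. The definition of $\sigma^\circ$ excludes the second alternative, so $\sigma^\circ$ is calibrated on $F_{i_0}$. Therefore
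\begin{equation}\label{eq:far}
 d_i(\sigma^\circ)\ge d_{i_0}(\sigma^\circ)\ge\kappa-o(1)\qquad(i\le j).
\end{equation}
In particular, $\sigma^\circ$ is in a later class than each of $\sigma_1,\ldots,\sigma_j$.

\emph{Step 2: the alternatives for each $I$.} Fix a nonempty $I\subseteq[j]$. For each $i\notin I$, insert a clause with all its literals in $B_i$, the first outside $\bigcup_{i'\in I}F_{i'}$, and the second true under $\sigma^\circ$. By (a) and inclusion--exclusion, the choices for the first literal have mass at least $\E[u(1-u)^{|I|}]-\vartheta-o(1)$. For the second use~\eqref{eq:far}. Again the insertion principle applies.

By Lemma~\ref{lem:repair}, we may assume that the class of each $\sigma_i$, $i\in I$, contains a surviving solution $\varsigma_i$. It precedes $\sigma^\circ$ and has $F(\varsigma_i)\approx F_i$. All surviving predecessors of $\sigma^\circ$ are false on $\bigcap_{i\in I}B_i$, which contains all of $E_I$ except mass $j\vartheta$. Lemma~\ref{lem:dichotomy} shows that $\sigma^\circ$ is calibrated on $E_I$ or is false on all but $o(1)$ of $E_I$.

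\emph{Step 3: $\sigma^\circ$ is calibrated on every $E_I$.} We use induction on $|I|$. For $I=\emptyset$ use~\eqref{eq:calibration}, and for $|I|=1$ use Step~2 and~\eqref{eq:far}. Otherwise write $I=I'\cup\{a,b\}$ with distinct $a,b\notin I'$. If $\sigma^\circ$ were false on nearly all of $E_I$, then $E_{I'\cup\{a\}}$ and $E_{I'\cup\{b\}}$ would be nearly disjoint inside $E_{I'}\cap\neg F(\sigma^\circ)$. Calibration on the three smaller index sets, with powers of $x$ as test functions, would give
\[
 \E[\ub u^n]\ge2\,\E[\ub u^{n+1}]\qquad(n\ge|I'|).
\]
This fails for large $n$, because $\Prb(u>1/2,\ \ub>0)>0$.

Taking $I=[j]$, we see that $\sigma^\circ$ is true on part of $A_{j+1}\approx E_{[j]}$. It cannot precede $\sigma_{j+1}$, so $\sigma^\circ=\sigma_{j+1}$. Its calibration gives (a) for $j+1$. The groups do not depend on $\vartheta$, so letting $\vartheta\to0$ gives (b) for $j$.
\end{proof}

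\begin{corollary}[Identification of the clusters]\label{cor:clusters}
Fix $j$. W.h.p., for every $m\ge m_0$ with $\sigma_{j+1}\notin S_m$, the clusters of $S_m$ are the nonempty sets $K_i\cap S_m$, and each has $\bb(K_i\cap S_m)\approx F_i$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:structure}, different groups are at distance at least $(2\kappa-o(1))N>\rho N$. Let $\sigma\in K_i\cap S_m$. Its repairs have the same lifetime and are within distance $o(N)$, so they stay in $K_i\cap S_m$. Thus $F_i\lesssim\bb(K_i\cap S_m)\lesssim F(\sigma)$. Both outer sets have mass $c_1+o(1)$, so all three nearly coincide. By Lemma~\ref{lem:connection}, $K_i\cap S_m$ is connected.
\end{proof}

\section{The number of clusters}\label{sec:law}

\subsection{Tightness}

We must exclude that a few clauses destroy an unbounded number of clusters and end the process.

\begin{lemma}[Deleting a clause]\label{lem:delay}
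Let $\Lambda_i$ be the increase in $T$ when $C_i$ is deleted and the other clauses keep their indices. Then $\Lambda_1$ is uniformly integrable over $N$.
\end{lemma}
\begin{proof}
Let $G_v$ be the increase when all clauses containing $v$ are deleted. In continuous time it counts the arrivals during the delay in~\ref{in:delete}. By the strong Markov property, $\Prb(G_v>2t)$ is at most the probability of a delay above $t$ plus $\Prb(\Po(t)>2t)$. For large $B$, the first-moment bound gives an exponential tail for survival beyond time $BN$. Hence $\E G_v^{5/4}=O(1)$.

Put $M=\lfloor N/16\rfloor$. On $\{T\ge M\}$ the first $M$ clauses are exchangeable. Also $\Lambda_i\le G_v$ whenever $C_i$ contains $v$. With $\deg v$ the degree in $\Phi_M$, H\"older's inequality gives
\[
 \E\big[\Lambda_1^{6/5};\,T\ge M\big]\le\frac1M\sum_v\E\big[G_v^{6/5}\deg v\big]=O(1).
\]
If $\Phi_M$ is unsatisfiable, Hall's theorem gives $s+1$ clauses on at most $s$ variables, for some $s$. This has probability at most $\sum_{s\ge1}\binom Ns\binom M{s+1}(s/N)^{3s+3}=O(N^{-3})$. Since $\E\Lambda_1^{12/5}=O(N^{12/5})$, Cauchy--Schwarz shows that this event contributes $o(1)$.
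\end{proof}

\begin{lemma}[Tightness]\label{lem:tight}
For fixed $n$, $\lim_{j\to\infty}\limsup_{N\to\infty}\Prb(\sigma_j\in S_{T-n})=0$.
\end{lemma}
\begin{proof}
If $\sigma_j\in S_m$, then $\mu(\bb(S_m))\le c_{j-1}+o(1)$. As $c_j\to0$, it suffices to show that $\mu(\bb(S_{T-n}))\le c_h/2$ is unlikely for large $h$. Let $e_0,\ldots,e_n$ be clauses independent of the process. Since $C_{m+1},\ldots,C_{m+n+1}$ are independent of $\Phi_m$, the probability in question is at most $o(1)$ plus
\[
 \E\,\#\big\{m\ge m_0:\ \mu(\bb(S_m))\le c_h/2,\ \ \Phi_m\wedge e_0\wedge\cdots\wedge e_n\text{ is unsatisfiable}\big\}.
\]
Every counted $m$ has $S_m\ne\emptyset$. Prepending the $e_a$ one at a time bounds the count by a sum of $n+1$ variables with the law of $\Lambda_1$. The count is therefore uniformly integrable.

W.h.p.\ every counted $S_m$ contains the classes of $\sigma_1,\ldots,\sigma_h$, since otherwise $\bb(S_m)\supseteq A_h$. By Lemma~\ref{lem:repair}, up to probability $o(1)$, the count is zero unless each of $F_1,\ldots,F_h$ contains all literals of some $e_a$. By Proposition~\ref{prop:structure}(a), the probability of that event tends to
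\[
 \E\Big(1-\prod_{a=0}^n(1-P_a)\Big)^h,
\]
where the $P_a$ are independent copies of $P$. This vanishes as $h\to\infty$, and uniform integrability completes the proof.
\end{proof}

\subsection{Completion of the proof}

The chain that appears next is the Bernoulli sieve. The renewal calculation for its last states is known~\cite{GINR}; we include it because it is short.

\begin{proof}[Proof of Theorem~\ref{thm:last}]
Part (ii) follows from Lemma~\ref{lem:tight}, Corollary~\ref{cor:clusters}, Proposition~\ref{prop:structure}(a) and polynomial approximation. For slowly growing $L$, the surveys on $\Phi_T$ and $\Phi_{m_0}$ agree at all but $o(N)$ literals.

For (i), fix a large $H$. Call $m\ge m_0$ \emph{regular} if $S_m$ has at most $H$ clusters and, for every $h$, the sets $\bb(K)$ of any $h$ of them intersect in mass within $\varepsilon_N$ of $c_h$. This includes the case $S_m=\emptyset$. Regularity depends only on $\Phi_m$, so the first regular index $m^*$ is a stopping time. If $\sigma_{H+1}\in S_m$, then $\mu(\bb(S_m))\le c_H-2\delta_H+o(1)$. Together with Corollary~\ref{cor:clusters}, this shows that for $\varepsilon_N\to0$ slowly, w.h.p.\ the regular indices are exactly those with $\sigma_{H+1}\notin S_m$. In particular $m^*>m_0$. The corollary also shows that from $m^*$ onwards clusters shrink or vanish, but do not split.

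The next clause destroys a cluster $K$ exactly when all its literals lie in $\bb(K)$. At a regular index, it destroys $h$ specified clusters with probability $c_h^k+o(1)=\E P^h+o(1)$. By inclusion--exclusion, the numbers of clusters from $m^*$ onwards asymptotically follow the Markov chain
\[
 p(i,j)=\binom ij\E\big[(1-P)^jP^{i-j}\big].
\]
Its absorption time has a geometric tail, so the approximation holds in total variation.

The chain starts from a large state when $H$ is large. Indeed, suppose it starts at or below a fixed $H'$. Then $T<m^*+n'$, except with probability $(1-c_{H'}^k)^{n'}+o(1)$. In that case $\sigma_{H+1}\in S_{m^*-1}\subseteq S_{T-n'}$. By Lemma~\ref{lem:tight}, this is unlikely as $H\to\infty$ with $n'$ fixed.

Let $\mathcal U$ be the renewal measure of the law of $-\ln(1-P)$. This law has mean $g$, and it is nonlattice because it charges every interval $(0,\varepsilon)$. Starting from $i$, the expected number of visits to $j\ge1$ is
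\[
 \int\binom ij e^{-js}(1-e^{-s})^{i-j}\,\mathcal U(ds).
\]
Put $s=\ln i+t$. As $i\to\infty$, the integrand converges locally uniformly to $e^{-jt}\exp(-e^{-t})/j!$, whose integral is $1/j$. It is dominated by $e^{-jt}\exp(-e^{-t}/2)$. By the key renewal theorem, the expected number of visits tends to $1/(jg)$. Hence the probability that $S_T,\ldots,S_{T-n}$ have $j_0,\ldots,j_n$ clusters tends to
\[
 \frac1{j_ng}\,p(j_n,j_{n-1})\cdots p(j_1,j_0)\,p(j_0,0).
\]
Now $p(j,0)=c_j^k$ and
\[
 \frac{p(i,j)}i=\frac1j\binom{i-1}{j-1}\E\big[(1-P)^jP^{i-j}\big]=\frac1j\,\Prb(J_1=i\mid J_0=j).
\]
By~\eqref{eq:J0}, the limit is $\Prb(J_0=j_0,\ldots,J_n=j_n)$.

Finally, condition the first $BN$ clauses to have distinct variables and, if required, to be distinct. Here $B$ is a large constant. This event has probability bounded away from zero, so all statements that hold w.h.p., and Lemma~\ref{lem:tight}, remain valid. In the conditioned model the next clause is within $o(1)$ of uniform in total variation. The proof above therefore applies to these models as well.
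\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ART} D.~Achlioptas and F.~Ricci-Tersenghi. Random formulas have frozen variables. \emph{SIAM J. Comput.} 39, 2009.
\bibitem{AV1} D.~Achlioptas and F.~Vorobyev. The random $k$-SAT threshold is at most the survey propagation prediction. arXiv:2611.40512, 2026.
\bibitem{AV2} D.~Achlioptas and F.~Vorobyev. The random $k$-SAT threshold. arXiv:2612.21251, 2026.
\bibitem{AB} D.~Aldous and A.~Bandyopadhyay. A survey of max-type recursive distributional equations. \emph{Ann. Appl. Probab.} 15, 2005.
\bibitem{ACGM} P.~Ayre, A.~Coja-Oghlan, P.~Gao and N.~M\"uller. The satisfiability threshold for random linear equations. \emph{Combinatorica} 40, 2020.
\bibitem{BZ} A.~Braunstein and R.~Zecchina. Survey propagation as local equilibrium equations. \emph{J. Stat. Mech.}, P06007, 2004.
\bibitem{Carenini} G.~Carenini. Electronic Colloquium on Computational Complexity, Report 229, 2026.
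\bibitem{DSS} J.~Ding, A.~Sly and N.~Sun. Proof of the satisfiability conjecture for large $k$. \emph{Ann. of Math.} 196, 2022.
\bibitem{FL} S.~Franz and M.~Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} 111, 2003.
\bibitem{GINR} A.~Gnedin, A.~Iksanov, P.~Negadajlov and U.~R\"osler. The Bernoulli sieve revisited. \emph{Ann. Appl. Probab.} 19, 2009.
\bibitem{MMW} E.~Maneva, E.~Mossel and M.~Wainwright. A new look at survey propagation and its generalizations. \emph{J. ACM} 54, 2007.
\bibitem{MMZ} S.~Mertens, M.~M\'ezard and R.~Zecchina. Threshold values of random $K$-SAT from the cavity method. \emph{Random Structures Algorithms} 28, 2006.
\bibitem{MMoZ} M.~M\'ezard, T.~Mora and R.~Zecchina. Clustering of solutions in the random satisfiability problem. \emph{Phys. Rev. Lett.} 94, 2005.
\bibitem{MPZ} M.~M\'ezard, G.~Parisi and R.~Zecchina. Analytic and algorithmic solution of random satisfiability problems. \emph{Science} 297, 2002.
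\bibitem{MZKST} R.~Monasson, R.~Zecchina, S.~Kirkpatrick, B.~Selman and L.~Troyansky. Determining computational complexity from characteristic `phase transitions'. \emph{Nature} 400, 1999.
\bibitem{NSS} D.~Nam, A.~Sly and Y.~Sohn. One-step replica symmetry breaking of random regular NAE-SAT. \emph{Proc. FOCS}, 2021.
\bibitem{OAI} OpenAI. Computing the random 3-SAT threshold. Preprint, 2026.
\bibitem{Pan} D.~Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973, 2026.
\bibitem{PT} D.~Panchenko and M.~Talagrand. Bounds for diluted mean-fields spin glass models. \emph{Probab. Theory Related Fields} 130, 2004.
\bibitem{RA} A.~Ruzmaikina and M.~Aizenman. Characterization of invariant measures at the leading edge for competing particle systems. \emph{Ann. Probab.} 33, 2005.
\bibitem{Ton} F.~L.~Toninelli. About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model. \emph{Europhys. Lett.} 60, 2002.
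\bibitem{WYYZ} C.~Wang, Y.~Yin, Y.~Yu and Y.~Zhang. Single-variable connectivity in random $k$-SAT. arXiv:2611.05981, 2026.
\end{thebibliography}

\end{document}
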